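\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}

\begin{document}

\title[The problems of Bonnesen and Klee]{Convex bodies with maximal sections of constant volume and the same projection function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge3$ we construct continuum many pairwise non-congruent smooth convex bodies whose maximal hyperplane sections all have one and the same volume and whose projection functions coincide. This strengthens the known solution of Klee's problem and answers a question of T.~Bonnesen in the negative in $\R^3$, as well as in all other odd dimensions.
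\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$ be a convex body. Its {\it maximal section function} and its {\it projection function} are defined for $u\in\mathbb S^{d-1}$ by
$$
M_K(u)=\max_{t\in\R}\mathrm{vol}_{d-1}\bigl(K\cap(u^\perp+tu)\bigr),\qquad P_K(u)=\mathrm{vol}_{d-1}(K|u^\perp),
$$
where $K|u^\perp$ is the orthogonal projection of $K$ onto the hyperplane $u^\perp$. Either function determines $K$ within the class of origin-symmetric bodies, \cite{Ga}. In the plane, the bodies of constant width show that without symmetry even both together do not.

In the 1920s T.~Bonnesen asked whether $M_K$ and $P_K$ together determine an arbitrary convex body in $\R^3$ (see \cite{BF}, page 51, and \cite{NRZ2}). V.~Klee, \cite{Kl}, asked whether $M_K$ alone does, and whether a body with constant $M_K$ has to be a ball.

Both questions of Klee have negative answers. The first was settled by Gardner, Ryabogin, Yaskin and Zvavitch, \cite{GRYZ}. The second was settled by Nazarov, Ryabogin and Zvavitch, \cite{NRZ1}, who found a non-spherical body of revolution with $M_K\equiv const$ for every $d\ge3$. The same authors showed in \cite{NRZ2} that for {\it even} $d\ge4$ two essentially different bodies can share $M_K$, $P_K$, and the central section function $A_K(u)=\mathrm{vol}_{d-1}(K\cap u^\perp)$. Their argument needs $(d-2)/2$ to be an integer. To our knowledge, Bonnesen's question has remained open in all odd dimensions, including the one in which it was asked.

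We prove that uniqueness fails in every dimension, and that it already fails among the bodies with constant $M_K$. Write $\kappa_n$ for the volume of the unit ball in $\R^n$.

\begin{theorem}\label{main}
For every $d\ge3$ there is a family of continuum many pairwise non-congruent convex bodies of revolution in $\R^d$ such that any two of its members $K$, $L$ satisfy
$$
M_K\equiv M_L\equiv\kappa_{d-1},\qquad P_K\equiv P_L .
$$
The bodies have $C^\infty$ boundaries of positive curvature and can be taken in any $C^\infty$-neighborhood of the unit ball. For even $d$ one can have $A_K\equiv A_L$ as well.
\end{theorem}

In all dimensions but two, we can even deform a body without changing either function.

\begin{theorem}\label{flex}
Let $d\ge3$, $d\ne4,6$, and let $n\in\mathbb N$. Every $C^\infty$-neighborhood of the unit ball contains pairwise non-congruent convex bodies of revolution $K_\lambda$, depending smoothly on a point $\lambda$ of an open ball in $\R^n$, such that $M_{K_\lambda}\equiv\kappa_{d-1}$ and $P_{K_\lambda}$ does not depend on $\lambda$.
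\end{theorem}

\begin{remark}
We do not settle the question, mentioned in \cite{NRZ2}, whether $M_K\equiv c_1$ and $P_K\equiv c_2$ can hold with $c_1<c_2$. Bodies of revolution cannot give such an example, since they satisfy $M_K(u)=P_K(u)$ for $u$ orthogonal to the axis.
\end{remark}

As in \cite{NRZ1}, we prescribe the hyperplanes of the maximal sections and recover the body from two integral equations of Abel type. For even $d$ we then combine the locality discovered in \cite{NRZ1} with the reflection and Borsuk--Ulam argument of \cite{NRZ2}. The main new work is for odd $d$. There the derivative of $P_K$ along the set of bodies with constant $M_K$ is described, up to smoothing terms, by the operator $\psi\mapsto\psi-w\cdot\psi\circ T$, where $T$ is a diffeomorphism of an interval. This operator vanishes at the ball, but at a suitable nearby body it is surjective and has an infinite-dimensional kernel. The link between one-sided invertibility of such operators and the values of $w$ at the fixed points of $T$ is classical, see \cite{AM}, \cite{KK}. We pass to the non-linear problem by the Nash--Moser Theorem, as is done for Zoll metrics in \cite{Gu}, \cite{AMN}.

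Section 2 sets up and solves the integral equations. Section 3 proves Theorem \ref{main} for even $d$. Section 4 proves Theorem \ref{flex}, which contains Theorem \ref{main} for odd $d$. The terminology of tame maps and three analytic lemmas are in the Appendix.

\section{Reduction to two integral equations}

Put $p=\frac{d-2}2$. For $0<c<1$ let $\E_c$ be the space of $C^\infty$ functions on $[0,1]$ vanishing on $[0,c]$, with the $C^j$-norms $\|\cdot\|_j$, and let $\E=\E_{1/2}$. Points of $\R^d$ are written as $(x,y)\in\R\times\R^{d-1}$.

Let $G$ be a function on $[-1,1]$, put $G_\pm(t)=G(\pm t)$, and assume that $G_\pm-1$ are small elements of $\E$. Define
$$
g=G^{1/(d-1)},\qquad H(t)=1-t\int_0^t\frac{g(s)-1}{s^2}\,ds,\qquad \xi=tg+H'.
$$
Then $H-tH'=g$ and $\xi'=g-(1-t^2)g'/t$. Being $C^2$-close to $1$, the function $u\mapsto H(u_1)$ on $\mathbb S^{d-1}$ is the support function of a $C^\infty$ convex body of revolution $K$ with positive curvature. The boundary point with normal $(t,\sqrt{1-t^2}\,e)$, $|e|=1$, is $(\xi(t),\sqrt{1-t^2}\,g(t)e)$. Thus $K=\{|y|^2\le F(x)\}$, where
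\begin{equation}\label{F}
F(\xi(t))=(1-t^2)g^2(t),\qquad F'(\xi(t))=-2tg(t).
\end{equation}
In the slab $|x|\le\frac12$ the body coincides with the unit ball.

\begin{lemma}\label{proj}
The function $P_K$ is determined by $G_++G_-$.
\end{lemma}

\begin{proof}
The principal radii of curvature are $\xi'$ and $g$, the latter with multiplicity $d-2$. Their product is $G-\frac{1-t^2}{(d-1)t}G'$, and its even part is determined by the even part of $G$. By Cauchy's projection formula, \cite{Ga}, $P_K$ depends only on the even part of this product.
\end{proof}

Now take a small $z\in\E$. For $0<r\le1$ put $\tau=r^{-2}-1$ and
$$
\Delta(r,x)=F(x)-\tau\,(x-z(r))^2,
$$
$$
\A(r)=\int_{\{\Delta>0\}}\Delta^p\,dx,\qquad \B(r)=\int_{\{\Delta>0\}}\Delta^{p-1}(x-z(r))\,dx .
$$
We write $\Delta_r$, $\Delta_x$ for the partial derivatives of $\Delta$, so $\Delta_r$ involves $z'$. We write $\A_z$, $\B_z$ for the derivatives with respect to the number $z(r)$ when $r$ and $G$ are fixed. The next statement is a form of Lemmas 1 and 2 of \cite{NRZ1}.

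\begin{lemma}\label{sect}
We have $M_K\equiv\kappa_{d-1}$ provided that, for all $r$,
\begin{equation}\label{sys}
\A(r)=\frac{\kappa_{d-1}}{\kappa_{d-2}}\,r,\qquad \B(r)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<r<1$. The hyperplane $y_1=\sqrt\tau\,(x-z(r))$ has a unit normal $u$ with $u_1^2=1-r^2$ and meets $K$ in a set of volume $\kappa_{d-2}\A(r)/r$. Since $\A_z=2p\tau\B=0$, Brunn's concavity theorem shows that this section is maximal. The other directions follow by rotation invariance and continuity.
\end{proof}

The function $\Delta(r,\xi(t))$ is a small perturbation of $1-t^2/r^2$. Hence it has exactly two zeros $t=\pm t_\pm(r)$, both simple. The $t_\pm$ are increasing diffeomorphisms of $[0,1]$, equal to the identity on $[0,\frac12]$. Factor out the two zeros and substitute $t=-t_-+s(t_++t_-)$. Then $\A$ and $\B$ become integrals over $[0,1]$ of smooth functions against the fixed weights $(s(1-s))^p$ and $(s(1-s))^{p-1}$. Also, (\ref{sys}) holds automatically for $r\le\frac12$. It follows that
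\begin{equation}\label{map}
(G_+-1,\,G_--1,\,z)\mapsto\Bigl(\A-\frac{\kappa_{d-1}}{\kappa_{d-2}}\,r,\ \B,\ z\Bigr)
\end{equation}
is a smooth tame map from a neighborhood of zero in $\E^3$ to $\E^3$.

For the ball, $\Delta$ is symmetric about $x=(1-r^2)z$, so $\B=-r^2z\int\Delta^{p-1}dx$. Therefore
\begin{equation}\label{Bz}
\B_z=-r^2\int_{-r}^r\Delta^{p-1}dx\qquad\text{for } G\equiv1,\ z=0,
\end{equation}
and $\B_z<0$ on $[\frac12,1]$ for all nearby $G$ and $z$.

From now on a dot denotes a first variation. The Abel operator $I^\beta$ is defined in Lemma \ref{abel}.

\begin{lemma}\label{lin}
Fix $z$, vary $G$ with $\dot G=\gamma$, and put $f_\pm=\gamma_\pm\circ t_\pm$. Then
\begin{equation}\label{linear}
\begin{aligned}
-\tfrac{d-1}2\,(I^{p+1})^{-1}\dot\A&=a_+f_++a_-f_-+V_1f_++V_2f_-,\\
-\tfrac{d-1}2\,(I^{p})^{-1}\dot\B&=b_+f_+-b_-f_-+V_3f_++V_4f_- .
\end{aligned}
\end{equation}
Here $a_\pm,b_\pm$ are positive on $[\frac12,1]$ and the $V_i$ are Volterra operators with smooth kernels. The coefficients and the kernels are smooth tame functions of $(G,z)$, and
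\begin{equation}\label{a}
a_\pm(r)=\frac{t_\pm'(r)\,\Delta_r^{\,p}}{t_\pm(r)\,g^{2p-1}\,|\Delta_x|}\qquad\text{at } t=\pm t_\pm(r),\ x=\xi(t).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $\frac12<r<1$. By (\ref{F}), the variation of $F$ at the fixed point $x=\xi(t)$ is
$$
\dot F=2(1-t^2)g\dot g+2tg\dot\xi=2g\dot H .
$$
It vanishes for $|x|\le\frac12$, while $\Delta_x\ne0$ for $|x|\ge\frac12$. So, as $G$ varies, we can move each $x$ in such a way that $\Delta$ keeps its value; the velocity is $-\dot F/\Delta_x$. This change of variable gives
\begin{equation}\label{var}
\dot\A=-\int\Delta^p\,\partial_x\Bigl(\frac{\dot F}{\Delta_x}\Bigr)dx,\qquad
\dot\B=-\int\Delta^{p-1}\,\partial_x\Bigl(\frac{(x-z)\dot F}{\Delta_x}\Bigr)dx .
\end{equation}
Consider the part $x=\xi(t)\ge\frac12$. Since $\dot H=-t\int_0^t\dot g\,s^{-2}ds$ and $\dot g=\gamma g^{-2p}/(d-1)$, we have
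$$
\partial_t\Bigl(\frac{\dot F}{\Delta_x}\Bigr)=\frac{2\gamma(t)}{(d-1)\,t\,g^{2p-1}|\Delta_x|}+\omega(r,t)\int_0^t\frac{\gamma(s)\,ds}{s^2g^{2p}(s)}
$$
with a smooth $\omega$. Substitute $t=t_+(\rho)$. Then $\Delta=(r-\rho)Q(r,\rho)$, where $Q(r,r)=\Delta_r$. The function $Q$ is smooth and positive on $[\frac12,1]^2$, being close to $(r+\rho)/r^2$. After a change of the order of integration, the term with $\omega$ produces a kernel equal to $(r-\rho)^{p+1}$ times a smooth function. Hence this part of $\dot\A$ equals
$$
-\frac2{d-1}\int_{1/2}^r(r-\rho)^pk(r,\rho)f_+(\rho)\,d\rho,\qquad k\text{ smooth},\quad k(r,r)=a_+(r).
$$
The corresponding part of $\dot\B$ has the same form, with exponent $p-1$ and diagonal value $b_+=a_+|x-z|/\Delta_r>0$. The parts $x\le-\frac12$ are obtained by the reflection $(x,z)\mapsto(-x,-z)$, which preserves $\A$ and changes the sign of $\B$. It remains to apply Lemma \ref{abel}(ii).
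\end{proof}

\begin{proposition}\label{chart}
There are $N,N',\delta,\delta'$ such that, for every $z\in\E$ with $\|z\|_N<\delta$, system (\ref{sys}) has exactly one solution $G=G(z)$ with $G_\pm-1\in\E$ and $\|G_\pm-1\|_{N'}<\delta'$. The map $z\mapsto G(z)$ is smooth tame. The corresponding bodies $K_z$ have the following properties.

{\rm(i)} $K_{-z}=-K_z$.

{\rm(ii)} If $z$ is changed by an element of $\E_c$, then $t_\pm$ do not change on $[0,c]$, and $G_\pm$ do not change on $[0,t_\pm(c)]$.

{\rm(iii)} If $z\ne0$ and $K_{\tilde z}$ is congruent to $K_z$, then $\tilde z=\pm z$.
\end{proposition}

\begin{proof}
The matrix of coefficients in (\ref{linear}) has determinant $-a_+b_--a_-b_+<0$. By Lemma \ref{abel}, the derivative of (\ref{map}) has a smooth tame family of inverses near zero, so the Nash--Moser Theorem gives $G(z)$. Uniqueness gives (i).

At a solution we have $\A_z=0$. Thus $\gamma=DG(z)\dot z$ is the unique solution of
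\begin{equation}\label{tan}
\dot\A=0,\qquad \dot\B=-\B_z\,\dot z,
\end{equation}
with $\dot\A,\dot\B$ as in Lemma \ref{lin}. Move $z$ along a segment with $\dot z\in\E_c$. By Lemma \ref{abel}, $f_\pm\in\E_c$. Hence $\dot g$ and $\dot\xi$ vanish on $[-t_-(c),t_+(c)]$, and so $\dot t_\pm=0$ on $[0,c]$. This proves (ii).

Since $\B_z<0$, the body $K_z$ determines $z$. For $z\ne0$ it is therefore not the unit ball. It is no other ball either, because its boundary contains a zone of the unit sphere. So it has only one axis of revolution. A congruence of $K_z$ and $K_{\tilde z}$ must preserve this axis and the hyperplane $x=0$ of the largest parallel. Hence $K_{\tilde z}=K_{\pm z}$, which proves (iii).
\end{proof}

Put $\PP(z)=G_+(z)+G_-(z)$. By Lemmas \ref{proj} and \ref{sect}, our task is to find large level sets of $\PP$. We may increase $N$ and decrease $\delta$, so all bodies below are as close to the ball as we wish.

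\section{The case of even dimensions}

Here $p$ is a positive integer. We will build a body consisting of infinitely many layers that can be reflected independently.

\medskip
{\bf Step 1}. Suppose that $z=0$ on an open interval. We claim that $\partial K_z$ coincides with the unit sphere wherever $|x|$ lies in this interval. The argument is that of \cite{NRZ1}, Section 3, Step 3.

On this interval $\Delta=F-\tau x^2$. Differentiate the equations (\ref{sys}) with respect to $\tau$, the first one $p$ times and the second one $p-1$ times, and compare with the ball. We get
$$
\int_{\{\Delta>0\}}x^{2p}dx=\int_{-r}^rx^{2p}dx,\qquad\int_{\{\Delta>0\}}x^{2p-1}dx=0 .
$$
Hence $\{\Delta>0\}=(-r,r)$ and $F(\pm r)=\tau r^2=1-r^2$. In particular, $t_\pm(r)=r$ and $G(\pm r)=H(\pm r)=1$ there.

\medskip
{\bf Step 2}. Call $c$ a {\it cut} of $z$ if $z$ vanishes near $c$ and
\begin{equation}\label{mom}
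\int_{-c}^cF^j(x)\,x^k\,dx=0\qquad\text{for } 0\le j\le p\text{ and } k=1,3,\dots,2p-1 .
\end{equation}
Given a cut $c$, let $\tilde z=z$ on $[0,c]$ and $\tilde z=-z$ on $[c,1]$. We claim that $K_{\tilde z}$ coincides with $K_z$ for $|x|\le c$ and with $-K_z$ for $|x|\ge c$.

By Step 1, the body glued in this way corresponds to the smooth function $\tilde G$ obtained by interchanging $G_+$ and $G_-$ on $[c,1]$, and $\|\tilde G_\pm-1\|_{N'}<\delta'$. For $r\le c$ the integrals $\A,\B$ of $(\tilde G,\tilde z)$ are those of $(G,z)$. For $r\ge c$ the interval of integration contains $(-c,c)$, and the contribution of $(-c,c)$ is a linear combination of the moments $\int_{-c}^cF^jx^kdx$ with $j\le p$, $k\le2p$. By (\ref{mom}), these moments are the same for $F(x)$ and $F(-x)$. So for $r\ge c$ the integrals are those of $(G(-z),-z)$. Thus (\ref{sys}) holds, and the claim follows from uniqueness.

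Consequently, $\PP(\tilde z)=\PP(z)$, and every cut of $z$ is a cut of $\tilde z$. Moreover, the unordered pair of values of the radial function at $\pm u$ is the same for $K_z$ and $K_{\tilde z}$, so $A_{K_z}\equiv A_{K_{\tilde z}}$.

\medskip
{\bf Step 3}. Let $c_n=\frac34-\frac1{4n}$. We choose inductively non-zero $z_n\in C_c^\infty(c_n,c_{n+1})$ with $\|z_n\|_{N+n}<2^{-n-1}\delta$ so that $c_1,\dots,c_{n+1}$ are cuts of $z_1+\dots+z_n$. The point $c_1$ is a cut of the zero function.

Suppose that $z_1,\dots,z_{n-1}$ are chosen. By Proposition \ref{chart}(ii), $c_1,\dots,c_n$ are cuts of $z_1+\dots+z_{n-1}+\zeta$ for every small $\zeta\in C_c^\infty(c_n,c_{n+1})$. By Step 2 with $c=c_n$, the finitely many integrals in (\ref{mom}) with $c=c_{n+1}$ are odd continuous functions of $\zeta$. By the Borsuk--Ulam Theorem, they have a common zero $z_n$ on any small sphere in a subspace of sufficiently large finite dimension.

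For a sequence $\sigma$ of signs put $z^\sigma=\sum\sigma_nz_n$. The series converges in $\E$ uniformly in $\sigma$. By Proposition \ref{chart}(ii), all $c_n$ are cuts of $\sum z_n$. Any change of finitely many signs is a composition of operations from Step 2, so it affects neither $\PP$ nor the central section function. By continuity, these do not depend on $\sigma$ at all. The bodies $K_{z^\sigma}$ with $\sigma_1=1$ are pairwise non-congruent by Proposition \ref{chart}(iii). Theorem \ref{main} is proved for even $d$.

\section{The case of odd dimensions and smooth families}

In this section $d\ne4,6$. For the body $K_z$ define, on $[\frac12,1]$,
$$
T=t_+\circ t_-^{-1},\qquad w=\frac{a_+}{a_-}\circ t_-^{-1},\qquad U\psi=w\cdot\psi\circ T .
$$
If the Volterra terms in (\ref{linear}) are ignored, the equation $\dot\A=0$ reads $\gamma_-=-U\gamma_+$, and the variation of $\PP$ is $(I-U)\gamma_+$.

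We first compute $w$ at the fixed points of $T$. Then we find a body for which $T$ has two consecutive fixed points, with $w>1$ at one and $w<1$ at the other. This creates a large kernel of $I-U$. We keep $T'=1$ at both points, so that $I-U$ has a right inverse in all the spaces $C^j$ at once. Finally, we restore the Volterra terms and return to the non-linear problem.

\medskip
{\bf Step 1}. We claim that
\begin{equation}\label{pole}
w(1)=T'(1)^{p+1},
\end{equation}
and that for $s=t_-(r)<1$,
\begin{equation}\label{node}
T(s)=s,\quad T'(s)=1\qquad\Longrightarrow\qquad \operatorname{sign}(w(s)-1)=\operatorname{sign}z'(r).
\end{equation}

Differentiating $\Delta(r,\xi(\pm t_\pm(r)))=0$, we get $\Delta_r=t_\pm'\,\xi'\,|\Delta_x|$. At $r=1$ we have $\xi'=g$ and $|\Delta_x|=2g$. So (\ref{a}) gives $a_\pm(1)=2^{p-1}t_\pm'(1)^{p+1}$, which proves (\ref{pole}).

In (\ref{node}) we have $t_+(r)=t_-(r)=s$ and $t_+'(r)=t_-'(r)$. Put $Y_\pm=|\xi(\pm s)-z(r)|$. The equation $\Delta=0$ says that $Y_\pm=\nu g(\pm s)$, where $\nu=\sqrt{(1-s^2)/\tau}$. Therefore, at $t=\pm s$,
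$$
|\Delta_x|=2g\,(s+\tau\nu),\qquad
\Delta_r=\frac{2Y_\pm^2}{r^3}\pm2\tau Y_\pm z'=\frac{2\nu^2g^2}{r^3}\Bigl(1\pm\frac{\tau r^3z'}{Y_\pm}\Bigr).
$$
The powers of $g$ in (\ref{a}) cancel, and we obtain
$$
w(s)=\Bigl(\frac{1+\tau r^3z'(r)/Y_+}{1-\tau r^3z'(r)/Y_-}\Bigr)^p .
$$
This proves (\ref{node}).

\medskip
{\bf Step 2}. We compute the variation of $T$ at $z=0$ in a direction $\dot z=m\in\E$. By Proposition \ref{chart}(i), the function $\alpha=\dot H'$ is even. For the ball, $\dot F=2\dot H$ and $\Delta_x=-2x/r^2$. So (\ref{Bz}), (\ref{var}) and (\ref{tan}) give
\begin{equation}\label{mean}
m(r)\int_0^r(r^2-x^2)^{p-1}dx=\int_0^r(r^2-x^2)^{p-1}\alpha(x)\,dx .
\end{equation}
Put $v_m=\alpha-m$. At $t=r$, the variation of $\Delta(r,\xi(t))=(1-t^2)g^2-\tau(\xi-z)^2$ is $2\tau r(r\dot g-\dot\xi+m)=-2\tau r\,v_m(r)$, and its $t$-derivative is $-2/r$. Hence $\dot t_+=-(1-r^2)v_m$. By symmetry $\dot t_-=-\dot t_+$, and so
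\begin{equation}\label{Tdot}
\dot T(t)=-2(1-t^2)\,v_m(t).
\end{equation}

\begin{lemma}\label{choice}
There are points $\frac12<s_1<s_2<1$ with the following properties.

{\rm(i)} The five functionals $v_m(s_1)$, $v_m'(s_1)$, $v_m(s_2)$, $v_m'(s_2)$, $v_m''(s_2)$ of $m$ are linearly independent on $\E$. The last three are independent on $\E_c$ for some $c>s_1$.

{\rm(ii)} There is $m\in\E$ such that $m'(s_1)>0>m'(s_2)$ and, on $[s_1,1]$, the function $v_m$ equals $v_*(t)=(t-s_1)^2(s_2-t)^3$ times a positive smooth function.
\end{lemma}

\begin{proof}
In the variable $r^2$, equation (\ref{mean}) says that $r^{2p-1}m$ is a non-zero constant multiple of $I^p(\alpha/r)$.

Let $d$ be odd, and take any $s_1<s_2$ in $(\frac12,1)$. Suppose that $\frac12\le a<b<s<1$ and $m\in C_c^\infty(a,b)$. Since $p$ is not an integer, the inversion formula of Lemma \ref{abel} gives
$$
v_m(r)=c_p\int_a^b r\,(r^2-x^2)^{-p-1}x^{2p}m(x)\,dx,\qquad s\le r\le1,\quad c_p\ne0 .
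$$
These functions are dense in $C^5[s,1]$ (a similar phenomenon for the fractional Laplacian was found in \cite{DSV}). Indeed, let a continuous functional $\Lambda$, acting in $r$, annihilate all of them. The function $x\mapsto\Lambda\bigl(r(r^2-x^2)^{-p-1}\bigr)$ is analytic for $|x|<s$ and vanishes on $(a,b)$. Its Taylor coefficients at $0$ then show that $\Lambda(r^{-2p-1-2k})=0$ for all $k\ge0$. Polynomials in $r^{-2}$ are dense in $C^5[s,1]$, so $\Lambda=0$.

Taking first $s=s_1$, and then $s=s_2$ with $a>s_1$, we get (i). For (ii), start with any $m$ whose derivative has the required signs. Add an element of $C_c^\infty(a,b)$, $b<s_1$, so that $v_m-v_*$ becomes very small in $C^5[s_1,1]$. A further small correction from a fixed five-dimensional subspace of $C_c^\infty(a,b)$ makes the five functionals vanish. Then $(v_m-v_*)/v_*$ is smooth and is bounded by $\max|(v_m-v_*)^{(5)}|/5!<1$.

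Let $d\ge8$ be even. Then $m\mapsto\alpha$ is a differential operator of order $p$ with non-vanishing leading coefficient, and by (\ref{mean}) it fixes the constants. Thus $v_m=\mathcal Lm'$, where $\mathcal L$ is a non-singular linear differential operator of order $p-1\ge2$. We can solve $v_m=v$ on $[s_i,1]$ for any smooth $v$, and extend $m$ to an element of $\E_c$ for any $c<s_i$. This gives (i). If $s_2$ is close to $s_1$, solutions of $\mathcal Lq=0$ take arbitrary pairs of values at $s_1,s_2$, because both $q(s_1)$ and $q'(s_1)$ can be prescribed. So we can solve $v_m=v_*$ with any given $m'(s_1)$, $m'(s_2)$, which gives (ii).
\end{proof}

{\bf Step 3}. We choose the body to be deformed. Put
$$
\Gamma_1(z)=\bigl(T(s_1)-s_1,\ T'(s_1)-1\bigr),\quad
\Gamma_2(z)=\bigl(T(s_2)-s_2,\ T'(s_2)-1,\ T''(s_2)\bigr).
$$
By (\ref{Tdot}) and Lemma \ref{choice}, the derivative of $(\Gamma_1,\Gamma_2)$ at $0$ maps some five-dimensional subspace onto $\R^5$ and annihilates the function $m$ from part (ii). The finite-dimensional implicit function theorem gives a smooth curve $z_\varepsilon=\varepsilon m+O(\varepsilon^2)$ on which $\Gamma_1$ and $\Gamma_2$ vanish. Since also $T(1)=1$, along this curve
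\begin{equation}\label{shape}
t-T(t)=\theta(t)\,(t-s_1)^2(s_2-t)^3(1-t),\qquad s_1\le t\le1,
\end{equation}
with a smooth $\theta$. By (\ref{Tdot}), $\theta/\varepsilon$ tends uniformly to the positive function $2(1+t)v_m/v_*$. Furthermore, $z_\varepsilon'(t_-^{-1}(s_i))=\varepsilon m'(s_i)+O(\varepsilon^2)$.

Fix a small $\varepsilon>0$ and put $z_*=z_\varepsilon\ne0$ and $r_1=t_\pm^{-1}(s_1)$. By (\ref{pole}), (\ref{node}) and (\ref{shape}),
\begin{equation}\label{signs}
\min\theta>0,\quad T'(1)<1,\quad w(s_1)>1,\quad w(s_2)<1,\quad w(1)<1 .
\end{equation}
Since $r_1\to s_1$ as $\varepsilon\to0$, Lemma \ref{choice}(i) also allows us to assume that $D\Gamma_2(z_*)$ is bijective on a three-dimensional subspace $W\subset\E_{r_1}$.

Let $X=\E_{r_1}\cap\ker D\Gamma_2(z_*)$, so that $\E_{r_1}=X\oplus W$. Apply the Nash--Moser Theorem to the map $(\zeta,\eta)\mapsto(\zeta,\Gamma_2(z_*+\zeta+\eta))$ on $X\times W$. We get a smooth tame map $\zeta\mapsto\eta(\zeta)\in W$, defined near $0\in X$, such that $\eta(0)=0$ and $\Gamma_2$ vanishes at
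$$
z(\zeta)=z_*+\zeta+\eta(\zeta).
$$
By Proposition \ref{chart}(ii), for $z=z(\zeta)$ we still have $t_\pm(r_1)=s_1$ and $\Gamma_1=0$, and
$$
\Phi(\zeta):=\PP(z(\zeta))-\PP(z_*)\in\E_{s_1}.
$$
Hence (\ref{shape}) persists, and by continuity (\ref{signs}) holds uniformly for $\zeta$ in a neighborhood of $0$. All operators below are taken at $z=z(\zeta)$ and are regarded as families with parameter $\zeta$.

\medskip
{\bf Step 4}. We construct a right inverse of $I-U$ on $\E_{s_1}$. Fix $s_1<b<b'<s_2$, and note that $T(t)<t$ on $(s_1,s_2)$. By (\ref{shape}) and (\ref{signs}), Lemma \ref{shift} applies to $U$ on the functions supported in $[b,1]$, where the fixed points are $s_2$ and $1$. It also applies to $U^{-1}\psi=(\psi/w)\circ T^{-1}$ on the functions supported in $[s_1,b']$, where the only fixed point is $s_1$.

Let $\chi$ be smooth, equal to $0$ on $[0,b]$ and to $1$ on $[b',1]$. With the inverses taken in these two spaces, put
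$$
Se=(I-U)^{-1}(\chi e)-U^{-1}(I-U^{-1})^{-1}\bigl((1-\chi)e\bigr).
$$
Then $S$ is a family of order $0$ on $\E_{s_1}$, and $(I-U)S=I$.

The kernel of $I-U$ in $\E_{s_1}$ is infinite-dimensional. Indeed, take an interval $\Omega\subset(b,b')$ so short that its images under the powers of $T$ are disjoint. For $f\in C_c^\infty(\Omega)$, the function
$$
(I-U)^{-1}f+U^{-1}(I-U^{-1})^{-1}f=\sum_{k\in\mathbb Z}U^kf
$$
belongs to the kernel and equals $f$ on $\Omega$. The kernel meets the range of $S$ only at $0$, so this range has infinite codimension.

\medskip
{\bf Step 5}. Given $\psi\in\E_{s_1}$, put $\gamma_+=\psi$, so that $f_+\in\E_{r_1}$. By (\ref{linear}) and Lemma \ref{abel}, the equation $\dot\A=0$ has a unique solution $f_-\in\E_{r_1}$, and the family $\psi\mapsto f_-$ has order $0$. The same equation shows that
$$
\gamma_-=-U\psi+C_0\psi,\qquad C_0\psi=-\frac{V_1f_++V_2f_-}{a_-}\circ t_-^{-1},
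$$
where $C_0$ has order $-1$. For this $\gamma$ put $J\psi=-\dot\B/\B_z\in\E_{r_1}$. By (\ref{tan}), $DG(z)J\psi=\gamma$. So $J$ is an injective smooth tame family, and
$$
D\PP(z)\,JS=(I-U+C_0)S=I+C_0S .
$$

Let $\pi:\E_{r_1}\to X$ be the projection along $W$, and put $R=\pi JS$. Then
$$
D\Phi(\zeta)R=I+C_0S+D\PP(z)Z,\qquad Z=\bigl(D\eta(\zeta)\pi+\pi-I\bigr)JS .
$$
The smooth tame family $Z$ takes values in the finite-dimensional space $W$. By continuity and linearity, $|Ze|\le C\|e\|_{j_0}$ for some $j_0$ and all small $\zeta$. Applying the tame estimates for $D\PP(z)$ to a basis of $W$, we see that $D\PP(z)Z$ has order $-1$. Thus $D\Phi(\zeta)R-I$ has order $-1$. The range of $R$ has infinite codimension in $X$ by Step 4, since $J$ is injective and $\dim W<\infty$.

Lemma \ref{level} now gives a smooth injective map $\lambda\mapsto\zeta(\lambda)$ from a ball in $\R^n$ to an arbitrarily small neighborhood of $0$ in $X$, along which $\Phi$ is constant. The bodies $K_{z(\zeta(\lambda))}$ have maximal section function $\kappa_{d-1}$ and a common projection function. The functions $z(\zeta(\lambda))$ are distinct and close to $z_*\ne0$, so no two of them are opposite. By Proposition \ref{chart}(iii), the bodies are pairwise non-congruent. This proves Theorem \ref{flex}, and with it Theorem \ref{main}.

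\section{Appendix}

We use the language of \cite{Ha}. A continuous map $\Phi$ is {\it tame} if near each point it satisfies $\|\Phi(x)\|_j\le C_j(1+\|x\|_{j+\mu})$ for some $\mu$ and all $j$. It is {\it smooth tame} if it is $C^\infty$ and is tame together with all its derivatives. Our spaces are finite-dimensional spaces, spaces of smooth functions on $[0,1]$ supported in a given closed interval, their products, and closed subspaces of finite codimension in these. All of them are tame spaces (\cite{Ha}, II.1.3). Multiplication, differentiation, integration against a fixed integrable weight, composition, and passage to a non-degenerate inverse or implicit function are smooth tame operations. This follows from the chain rule and the interpolation inequalities (see \cite{Ha}, II.2).

\medskip
\noindent{\bf Nash--Moser Theorem} (\cite{Ha}, III.1.1.1 and III.1.1.3). {\it Let $\Phi$ be a smooth tame map from an open subset of a tame space to a tame space. If the derivatives $D\Phi(x)$ have a smooth tame family of inverses (right inverses), then $\Phi$ has a smooth tame local inverse (right inverse) near each point.}

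\medskip
We also use \cite{Ha}, II.3.1.1: if a smooth tame family $L(x)$ of linear bijections has a tame family of inverses, then the latter is smooth tame. Only the estimates need checking, because they imply continuity through the identity $L(x)^{-1}-L(x')^{-1}=L(x)^{-1}(L(x')-L(x))L(x')^{-1}$.

We say that a smooth tame family $L(x)$ of linear maps has {\it order} $-k$ if locally, for some $j_0$ and $\mu$,
$$
\|L(x)f\|_{j+k}\le C_j\bigl(\|f\|_j+\|x\|_{j+\mu}\|f\|_{j_0}\bigr),\qquad j\ge j_0 .
$$
Orders add under composition. Multiplication by a function and composition with a diffeomorphism, both smooth tame in $x$, have order $0$. Induction on $j$ in the identity $f=e-Cf$ gives the following principle.

\smallskip
$(*)$ {\it If $C$ has order $-1$ and $I+C$ has a uniformly bounded inverse on the completion in the norm $\|\cdot\|_{j_0}$, then $(I+C)^{-1}$ preserves smooth functions and is a family of order $0$.}

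\begin{lemma}\label{abel}
Let $k$ be a smooth, possibly matrix-valued, function on $[\frac12,1]^2$ that is smooth tame in a parameter. Let $c\ge\frac12$, and for $f\in\E_c$ put $V_kf(r)=\int_{1/2}^rk(r,\rho)f(\rho)\,d\rho$.

{\rm(i)} On $\E_c$ the family $V_k$ has order $-1$, and $I+V_k$ has an inverse of order $0$.

{\rm(ii)} For $\beta>0$ the operator $I^\beta f(r)=\int_0^r(r-\rho)^{\beta-1}f(\rho)\,d\rho$ is a tame automorphism of each $\E_a$, $0<a<1$. Its inverse is a constant multiple of $(d/dr)^nI^{n-\beta}$, where $n>\beta$ is an integer. Moreover,
$$
(I^\beta)^{-1}\int_{1/2}^r(r-\rho)^{\beta-1}k(r,\rho)f(\rho)\,d\rho=k(r,r)f(r)+V_{k^\sharp}f(r),
$$
where $k\mapsto k^\sharp$ is a tame linear map.
\end{lemma}

\begin{proof}
Differentiation and interpolation give $\|V_kf\|_{j+1}\le C_j(\|k\|_0\|f\|_j+\|k\|_{j+1}\|f\|_0)$. Also $\|V_k^lf\|_0\le\|k\|_0^l\|f\|_0/l!$. So (i) follows from $(*)$.

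The operators $I^\beta$ are convolutions with integrable functions. On $\E_a$ they commute with each other and with $d/dr$, and so they are bounded in every norm. Applying $I^{n-\beta}$ to the integral in (ii), we get $\int_{1/2}^r(r-\rho)^{n-1}\tilde k(r,\rho)f(\rho)\,d\rho$, where
$$
\tilde k(r,\rho)=\int_0^1(1-s)^{n-\beta-1}s^{\beta-1}k(\rho+s(r-\rho),\rho)\,ds .
$$
The $n$-th derivative of this is $(n-1)!\,\tilde k(r,r)f(r)$ plus a Volterra term with kernel $\partial_r^n((r-\rho)^{n-1}\tilde k)$. That kernel vanishes for $k\equiv1$, and both assertions follow.
\end{proof}

\begin{lemma}\label{shift}
Let an increasing diffeomorphism $T$ of $[\frac12,1]$ and a positive function $w$ be smooth tame in a parameter, and let $U\psi=w\cdot\psi\circ T$. Fix a closed interval $D\subset(\frac12,1]$, a non-empty finite set $\Sigma\subset D$, and constants $c>0$, $q<1$. Assume that for all values of the parameter $T^{-1}(D)\subset D$,
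$$
|T(t)-t|\ge c\operatorname{dist}(t,\Sigma)^3\ \text{ on } D,\qquad w\le q\ \text{ and }\ T'\le1\ \text{ on }\Sigma .
$$
Then on the smooth functions supported in $D$ the operator $I-U$ has the inverse $\sum_{l\ge0}U^l$, which is a family of order $0$.
\end{lemma}

\begin{proof}
We work in a neighborhood on which $\|w\|_1$ and $\|T\|_2$ are bounded. Put $w_j=w\,(T')^j$ and $U_jf=w_j\cdot f\circ T$, and fix $q_1\in(q,1)$. For each $j$ there is $\delta_j>0$, independent of the parameter, such that $w_j\le q_1$ within distance $\delta_j$ of $\Sigma$.

If $T^lt\in D$, then $t,Tt,\dots,T^lt$ is a monotone sequence in $D$. At most $1+(c\delta_j^3)^{-1}$ of its terms are farther than $\delta_j$ from $\Sigma$. Hence
\begin{equation}\label{decay}
\|U_j^lf\|_0\le C_jq_1^l\|f\|_0
\end{equation}
for continuous $f$ supported in $D$.

Now let $\psi\in C^j$ be supported in $D$, and let $\psi-sU\psi=f$ with $0\le s\le1$. For $j\ge1$, the chain rule and interpolation give
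$$
\|\psi^{(j)}-sU_j\psi^{(j)}\|_0\le\|f\|_j+C_j\bigl(\|\psi\|_{j-1}+(\|w\|_j+\|T\|_{j+1})\|\psi\|_0\bigr).
$$
By (\ref{decay}) and induction on $j$,
$$
\|\psi\|_j\le C_j\bigl(\|f\|_j+(\|w\|_j+\|T\|_{j+1})\|f\|_0\bigr)
$$
uniformly in $s$. By the method of continuity, $I-U$ is invertible on the $C^j$ functions supported in $D$, for every $j$. The last inequality is the required estimate, and (\ref{decay}) with $j=0$ identifies the inverse with the series.
\end{proof}

\begin{lemma}\label{level}
Let $\Phi$ be a smooth tame map from a neighborhood of $0$ in a tame space $X$ to $Y=\E_c$. Suppose that $R(x):Y\to X$ is a smooth tame family of linear maps such that $C(x)=D\Phi(x)R(x)-I$ has order $-1$ and $R(0)Y$ has infinite codimension in $X$. Then, for every $n$, there is a smooth injective map from a ball in $\R^n$ to any given neighborhood of $0$ along which $\Phi$ is constant.
\end{lemma}

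\begin{proof}
Near $x=0$ we have $\|C(x)e\|_{j_0+1}\le A\|e\|_{j_0}$ with some $A$. There is a finite rank operator $\Pi:Y\to Y$, bounded in $\|\cdot\|_{j_0}$, such that $\|e-\Pi e\|_{j_0}\le\|e\|_{j_0+1}/(2A)$. To get it, take a smooth partition of unity $\varphi_i$ with short supports, replace $e^{(j_0)}$ by $\sum e^{(j_0)}(\min\operatorname{supp}\varphi_i)\,\varphi_i$, and integrate $j_0$ times from $0$. The family $C_1=(I-\Pi)C$ has order $-1$ and norm at most $\frac12$ in $\|\cdot\|_{j_0}$. By $(*)$, $(I+C_1)^{-1}$ is smooth tame.

Put $Y_0=\Pi Y$ and $\Psi(x,y)=\Phi(x)+y$ for $y\in Y_0$. Then
$$
V(x)e=(Rf,\,-\Pi Cf),\qquad f=(I+C_1)^{-1}e,
$$
is a smooth tame family of right inverses of $D\Psi$. In particular, $(I+C(0))Y+Y_0=Y$. So the preimage of $(I+C(0))Y$ under $D\Phi(0)$, which is $R(0)Y+\ker D\Phi(0)$, has finite codimension in $X$. Hence $\ker D\Phi(0)$ is infinite-dimensional.

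Let $l=n+\dim Y_0$. Choose $k_1,\dots,k_l\in\ker D\Phi(0)$ and a continuous linear map $\Lambda:X\to\R^l$ taking them to a basis. The vectors $(k_i,0)-V(x)D\Phi(x)k_i$ lie in $\ker D\Psi$, and for small $x$ the map $\Lambda$ takes their first components to a basis. Correcting $V$ by these vectors, we get a smooth tame family of right inverses for the derivative of $(x,y)\mapsto(\Psi(x,y),\Lambda x)$.

The Nash--Moser Theorem, applied in the given neighborhood, now provides smooth functions $x(\lambda)$, $y(\lambda)$ of a small $\lambda\in\R^l$ with
$$
\Phi(x(\lambda))=\Phi(0)-y(\lambda),\qquad\Lambda x(\lambda)=\lambda .
$$
Near a point where the rank of $Dy$ is maximal, this rank is constant. There the level sets of $y$ are manifolds of dimension at least $l-\dim Y_0=n$. Restricting $x(\lambda)$ to an $n$-dimensional ball embedded in one of them, we obtain the required map.
\end{proof}

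\end{document}
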